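\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{cleveref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\isom}{\simeq}
\newcommand{\fin}{{\operatorname{fin}}}
\newcommand{\Selhat}{{\widehat{\operatorname{Sel}}}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
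\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\crefname{theorem}{Theorem}{Theorems}
\crefname{proposition}{Proposition}{Propositions}
\crefname{lemma}{Lemma}{Lemmas}
\crefname{corollary}{Corollary}{Corollaries}
\crefname{remark}{Remark}{Remarks}
\crefname{section}{Section}{Sections}

\begin{document}

\title{The Brauer--Manin obstruction on Shimura curves of level one, uniformly in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that the Brauer--Manin obstruction cuts out exactly the rational points of the Shimura curve of large discriminant $D$, over every number field of degree at most $D^{1/25}$ with no quadratic step.
If the curve has no elliptic points, then finite descent is also the only obstruction to the Hasse principle over every quadratic field.
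\end{abstract}

\section{Introduction}

Mazur \cite{Mazur} proved that the modular curve $X_1(N)$ has no rational points other than cusps once $N$ is large.
Merel \cite{Merel} extended this to number fields, with a bound on $N$ that depends only on the degree.
Both proofs use a quotient of the Jacobian of rank zero over $\Q$, together with the expansions of modular forms at a cusp.

The Shimura curve $M^B$ of an indefinite division quaternion algebra $B$ over $\Q$ has no cusps, and its rational points have mostly been studied through Galois characters.
Jordan \cite{Jordan} gave a criterion for $M^B(k)$ to be empty when $k$ is imaginary quadratic, and Skorobogatov \cite{SkorobogatovCovering} showed that this criterion is a Brauer--Manin obstruction.
The criterion was extended to other fields by Rotger--de Vera-Piquero \cite{RdVP} and Arai \cite{Arai}, and to Shimura varieties of higher dimension by Matsuda \cite{Matsuda}.
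These results are sufficient conditions.
They ask for a prime of $k$ of odd inertia degree and for a ramified prime of $B$ outside a finite set that depends on $k$, so they give no bound in terms of the degree.

Behind them lies the question of Scharaschkin \cite{Scharaschkin} and Skorobogatov \cite[Section 6.2]{SkorobogatovTorsors}, whether the Brauer--Manin obstruction accounts for every failure of the Hasse principle on a curve.
Stoll \cite{Stoll} conjectures more precisely that $X(\A_k)^{\Br} = X(k)$ for every curve $X$ of genus at least two.
This is known when the Jacobian has a nonzero quotient whose Mordell--Weil and Tate--Shafarevich groups over $k$ are finite \cite[Theorem 8.6]{Stoll}.
For a Shimura curve over a general number field no such quotient is known to exist.

In this paper we prove this conjecture for Shimura curves over a large class of fields, with a bound that depends only on the degree.
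A \emph{quadratic step} of a number field $k$ is a pair of subfields $k_0 \subseteq k_1 \subseteq k$ with $[k_1:k_0] = 2$.
Fields of odd degree have no quadratic step.
Neither do primitive fields of degree at least $3$, where \emph{primitive} means that there is no field strictly between $\Q$ and $k$.
Let $D$ be the discriminant of $B$ and let $w = w_D$ be the main Atkin--Lehner involution.

\begin{theorem}[see \cref{main}] \label{intro1}
There is an absolute constant $D_0$ with the following property.
Assume that $D > D_0$, and let $X$ be $M^B$ or its quotient by a group of Atkin--Lehner involutions not containing $w$.
Then
\begin{equation*}
X(\A_k)^{\Br} = X(k)
\end{equation*}
for every number field $k$ of degree at most $D^{1/25}$ with no quadratic step.
\end{theorem}

\cref{main} also treats fields with quadratic steps: every point of the Brauer--Manin set is rational, or it is defined over a quadratic step whose Galois involution acts on it as $w$.
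From this we get obstructions of the kind found by Jordan and Skorobogatov, without any splitting conditions on $k$.

\begin{corollary} \label{intro2}
Fix $B$ with $D > D_0$.
Then $M^B(\A_k)^{\Br} = \varnothing$
\begin{enumerate}
\item for all but finitely many primitive fields $k$ with $3 \le [k:\Q] \le D^{1/25}$, and
\item for all quadratic fields $k$ outside a set of density zero, when they are ordered by the absolute value of the discriminant.
\end{enumerate}
\end{corollary}

If we allow nonabelian coverings, we can treat every quadratic field.

\begin{theorem}[\cref{quadratic}] \label{intro3}
Assume that $D$ is larger than an absolute constant and that neither $\Q(\sqrt{-1})$ nor $\Q(\sqrt{-3})$ splits $B$.
Then over every quadratic field, finite descent is the only obstruction to the Hasse principle for $M^B$.
\end{theorem}

The condition on $B$ says that $M^B$ has no elliptic points, and it holds for almost all discriminants.
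We also note a consequence for Grothendieck's section conjecture.
The recent preprint \cite{OpenAI} derives that conjecture for every curve of genus at least two whose finite descent set consists of its rational points, and \cref{intro1} verifies this hypothesis for $X$ over $k$.

Our results concern curves only.
The varieties of higher dimension in \cite{Matsuda} have trivial Albanese variety, and the method does not apply to them.
We also leave open the equality $X(\A_k)^{\Br} = X(k)$ for fields with a quadratic step.
Turca\c{s} \cite{Turcas} has deduced uniform statements on rational points of modular curves from the Bombieri--Lang conjecture, a proof of which has been announced (see \cite[Section 1.4]{Turcas}).
Statements of that kind do not determine the Brauer--Manin set, and we do not use them.

Following Kamienny and Merel, we take the trace of a point from $k$ to $\Q$ and map it to the winding quotient $J_e$.
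The main work is to determine the curves in a power of $M^B$ that are contracted in $J_e$ (\cref{contracted}).
The map from the square of $X_0(p)$ to its winding quotient was studied by Parent \cite{Parent}, under Brumer's conjecture on the dimension of that quotient.
We need no information on this dimension.
Instead we read the usual series for $L(f,1)$ as a relation among intersection numbers with Hecke correspondences.
We bound these from below by positivity, as in Mumford's gap principle \cite{Mumford}, and from above by a version of the volume estimate of Hwang--To \cite{HwangTo}, which Bakker--Tsimerman \cite{BT} applied to modular curves.
The passage to adelic points follows Stoll \cite{Stoll}.
For \cref{intro3} we construct a rational point by modularity, an idea due to Helm--Voloch \cite{HelmVoloch}; see also \cite{PVZ}.

\textit{Notation.}
We fix a maximal order $O_B$ of $B$ and an isomorphism $B \otimes \R \isom M_2(\R)$.
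We write $\Nrd$, $\Trd$ and $\gamma \mapsto \bar{\gamma}$ for the reduced norm, the reduced trace and the standard involution.
The curve $M^B$ is the coarse moduli scheme over $\Q$ of abelian surfaces with an action of $O_B$, which we call QM-abelian surfaces.
It is smooth, projective and geometrically connected, it has good reduction outside $D$, and it has no real points \cite{ShimuraReal}.
The Atkin--Lehner involutions $w_m$, for $m \mid D$, are defined over $\Q$.
They form a group of order $2^{\omega(D)}$, where $\omega(D)$ is the number of primes dividing $D$.

For a smooth projective curve $X$ over a number field $k$, we replace each archimedean factor of $X(\A_k)$ by its set of connected components.
We write $X(\A_k)^{\Br}$ for the Brauer--Manin set, and $X(\A_k)^{\fin}$ for the set of adelic points that survive every torsor under a finite \'etale group scheme.
By \cite[Corollary 7.3]{Stoll} we have
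\begin{equation*}
X(k) \subseteq X(\A_k)^{\fin} \subseteq X(\A_k)^{\Br}.
\end{equation*}
The ring of finite adeles of $k$ is $\A_{k,f}$, and $G_k$ is the absolute Galois group.

Throughout, $\varepsilon$ is an arbitrarily small positive number, and implied constants depend at most on $\varepsilon$.

\section{The winding quotients of Shimura curves} \label{Section:winding}

We begin with the standard facts on Hecke correspondences that we need.

For $n \ge 1$ let $O(n)$ be the set of elements of $O_B$ of reduced norm $n$, taken modulo $\pm 1$, and put $\Gamma = O(1)$.
Then $M^B(\C) = \Gamma \backslash \HH$.
The volume of this quotient for the form $\nu = dx \wedge dy / 4 \pi y^2$ is
\begin{equation*}
V = \frac{1}{12} \prod_{p \mid D} (p-1) \gg D^{1-\varepsilon}.
\end{equation*}
The Hecke correspondence $T_n$ sends $z$ to $\sum_{\gamma \in \Gamma \backslash O(n)} \gamma z$.
It is symmetric, its degree is at most $\sum_{m \mid n} m$, and $T_m = w_m$ for $m \mid D$.

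Give the space of holomorphic $1$-forms on a compact Riemann surface the inner product $(\phi, \phi') = \frac{i}{2} \int \phi \wedge \overline{\phi'}$.
By the Jacquet--Langlands correspondence, $H^0(M^B_\C, \Omega^1)$ has an orthonormal basis $\mathcal{B}$ indexed by the newforms of weight $2$ on $\Gamma_0(D)$.
For every $n$, the eigenvalue $a_n(\phi)$ of $T_n$ on $\phi \in \mathcal{B}$ is the $n$-th coefficient of the corresponding newform.
The root number of $L(\phi,s) = \sum a_n(\phi) n^{-s}$ is $-\prod_{p \mid D} (-a_p(\phi))$, which equals $-a_D(\phi)$ because $\omega(D)$ is even.
So the functional equation gives, for every $t > 0$,
\begin{equation} \label{Lvalue}
L(\phi,1) = \sum_{n \ge 1} \frac{a_n(\phi)}{n} \left( e^{-2\pi n/t} - a_D(\phi) e^{-2\pi nt/D} \right).
\end{equation}

The Jacobian $J$ of $M^B$ is isogenous over $\Q$ to the new part of $J_0(D)$, compatibly with the Hecke operators \cite{Ribet}.
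The \emph{winding quotient} $J_e$ is the quotient of $J$ over $\Q$, with connected kernel, whose $1$-forms are spanned by the $\phi \in \mathcal{B}$ with $L(\phi,1) \ne 0$.

\begin{theorem}[Kolyvagin--Logachev \cite{KL}, with \cite{BFH}] \label{KLtheorem}
The group $J_e(\Q)$ and the Tate--Shafarevich group of $J_e$ over $\Q$ are finite.
\end{theorem}

Let $\alpha \colon M^B \to J_e$ send $x$ to the class of $x - wx$.
If $L(\phi,1) \ne 0$ then $w^* \phi = -\phi$, so the corresponding form on $J_e$ pulls back under $\alpha$ to $2\phi$.

In the rest of this section $C$ is a smooth projective connected complex curve.
For nonconstant maps $f, g \colon C \to M^B_\C$ we put $I_n(f,g) = \deg (f,g)^* \mathcal{O}(T_n)$.
The K\"unneth decomposition of the class of $T_n$ gives
\begin{equation} \label{Kunneth}
I_n(f,g) = (\deg f + \deg g) \deg T_n - 2 \sum_{\phi \in \mathcal{B}} a_n(\phi) \operatorname{Re} (f^* \phi, g^* \phi).
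\end{equation}

\begin{definition}
Let $\tilde{f}$ and $\tilde{g}$ be lifts of $f$ and $g$ to $\HH$ on a small disc in $C$.
We call $f$ and $g$ \emph{isogenous} if $\tilde{f} = \gamma \tilde{g}$ for some $\gamma \in B$ of positive norm.
Such a $\gamma$ is unique up to $\Q^*$.
We take it primitive in $O_B$ and put $\kappa(f,g) = 1/\Nrd \gamma$.
If $f$ and $g$ are not isogenous we put $\kappa(f,g) = 0$.
Finally, $r_n(f,g)$ is the number of $\gamma \in O(n)$ with $\tilde{f} = \gamma \tilde{g}$.
\end{definition}

Thus $r_n(f,g)$ is $1$ if $n \kappa(f,g)$ is the square of a positive integer, and $0$ otherwise.
Isogenous maps satisfy $f^* \nu = g^* \nu$, so they have the same degree.
The maps $f$ and $wf$ are isogenous, and $\kappa(wf,wg) = \kappa(f,g) = \kappa(g,f)$.

\begin{lemma} \label{positivity}
Let $g_1, \dots, g_s$ be distinct maps in one isogeny class, and let $m_1, \dots, m_s$ be integers, not all zero.
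Then $\sum_{i,j} m_i m_j \kappa(g_i,g_j) \ge 1/\zeta(2)$.
\end{lemma}

\begin{proof}
Let $\mathcal{T}_p$ be the set of left $O_{B,p}$-lattices in $B_p$ modulo $\Q_p^*$.
It is the vertex set of a tree, namely the Bruhat--Tits tree if $p \nmid D$ and a single edge if $p \mid D$.
We root this tree at $O_{B,p}$ and write $d_p$ for its distance.
Let $\mathcal{T}$ be the product of the $\mathcal{T}_p$, restricted with respect to the roots, and put $\kappa(x,y) = \prod_p p^{-d_p(x_p,y_p)}$ for $x, y \in \mathcal{T}$.
Write $\tilde{g}_i = \gamma_i \tilde{g}_1$.
The lattices $O_B \gamma_i$ give distinct points $x_i \in \mathcal{T}$, and $\kappa(x_i,x_j) = \kappa(g_i,g_j)$.

In $\mathcal{T}_p$ write $u \le x$ if $u$ lies on the path from the root to $x$.
Put $c_u = 1$ if $u$ is the root and $c_u = 1 - p^{-2}$ otherwise.
Summing a geometric series gives
\begin{equation*}
p^{-d_p(x,y)} = \sum_{u \le x,\ u \le y} c_u \, p^{-d_p(u,x)} p^{-d_p(u,y)}.
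\end{equation*}
Give $\mathcal{T}$ the product order and multiply these identities over $p$.
We get
\begin{equation*}
\sum_{i,j} m_i m_j \kappa(x_i,x_j) = \sum_{u \in \mathcal{T}} c_u \Big( \sum_{i :\, x_i \ge u} m_i \kappa(u,x_i) \Big)^2,
\end{equation*}
where $c_u = \prod_p c_{u_p} \ge 1/\zeta(2)$.
If $u$ is maximal among the $x_i$ with $m_i \ne 0$, then the inner sum is a nonzero integer.
\end{proof}

Next we estimate $I_n(f,g)$.
For $z, z' \in \HH$ and $t \ge 1$ put
\begin{equation*}
s(z,z') = \frac{|z-z'|^2}{4 \operatorname{Im} z \operatorname{Im} z'}, \qquad
N_n(t) = \sup_{z,z'} \# \{ \gamma \in O(n) \mid s(z, \gamma z') \le 2t \}.
\end{equation*}

\begin{lemma} \label{intersection}
For nonconstant $f, g$, for $n \ge 1$ and for $t \ge 1$ we have
\begin{equation*}
0 \le I_n(f,g) + 2V r_n(f,g) \deg f \ll t^{-1/2} N_n(t) V (\deg f + \deg g).
\end{equation*}
\end{lemma}

\begin{proof}
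Write $dd^c = \frac{i}{2\pi} \partial \bar{\partial}$.
Let $\Delta$ be the diagonal of $\HH^2$ and let $\nu_1, \nu_2$ be the two pullbacks of $\nu$.
We have $dd^c \log s = [\Delta] + \nu_1 + \nu_2$.
We also have $|\partial_z \log s|^2 = \frac{1+s}{s} (2 \operatorname{Im} z)^{-2}$, and similarly in $z'$.
By the Cauchy--Schwarz inequality, outside $\Delta$,
\begin{equation} \label{gradient}
0 \le \frac{i}{2\pi} \partial \log s \wedge \bar{\partial} \log s \le 2 \, \frac{1+s}{s} (\nu_1 + \nu_2).
\end{equation}

Fix a smooth nonincreasing function $\eta$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.
Put
\begin{equation*}
h(s) = (1+s)^{-1/2} \eta(s/t), \qquad G(s) = -\int_s^\infty h(u) \frac{du}{u}.
\end{equation*}
Then $G(s) - \log s$ is smooth on $[0,\infty)$, and $G(s) = 0$ for $s \ge 2t$.
Therefore
\begin{equation*}
\theta := [\Delta] - dd^c G(s) = -\nu_1 - \nu_2 - dd^c (G(s) - \log s)
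\end{equation*}
is a smooth form on $\HH^2$.
It is invariant under the diagonal action of $\SL_2(\R)$, it vanishes where $s \ge 2t$, and its restriction to $\Delta$ is $-2\nu$.
Outside $\Delta$ we have
\begin{equation*}
\theta = -h(s)(\nu_1 + \nu_2) - s h'(s) \frac{i}{2\pi} \partial \log s \wedge \bar{\partial} \log s.
\end{equation*}
Since $h' \le 0$, the inequality \eqref{gradient} gives
\begin{equation} \label{thetabound}
\theta \le \big( -h - 2(1+s)h' \big) (\nu_1 + \nu_2) = \frac{2 (1+s)^{1/2}}{t} \, |\eta'(s/t)| \, (\nu_1 + \nu_2).
\end{equation}
By continuity this holds on all of $\HH^2$.
The coefficient on the right is $O(t^{-1/2})$ and vanishes for $s \ge 2t$.

Let $M' \to M^B_\C$ be the covering given by a torsion-free subgroup of finite index in $\Gamma$.
Replacing $C$ by a finite covering multiplies every term in the lemma by the same number, so we may assume that $f$ and $g$ lift to $M'$.
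The pullback of $T_n$ to $\HH^2$ is $\sum_{\gamma \in O(n)} (1 \times \gamma)^* \Delta$.
The locally finite sums $\sum_\gamma (1 \times \gamma)^* \theta$ and $\sum_\gamma (1 \times \gamma)^* G(s)$ are invariant under $\Gamma \times \Gamma$.
Hence the first one represents the class of the pullback of $T_n$ to $M' \times M'$, and
\begin{equation*}
I_n(f,g) = \int_C \sum_{\gamma \in O(n)} (\tilde{f}, \gamma \tilde{g})^* \theta.
\end{equation*}
A term with $\tilde{f} = \gamma \tilde{g}$ equals $-2 f^* \nu$, whose integral is $-2V \deg f$.
So the quantity in the lemma is $\int_C \Theta$, where $\Theta$ is the sum of the remaining terms.

The sum of $G(s(\tilde{f}, \gamma \tilde{g}))$ over the remaining $\gamma$ is a well-defined function $\Psi$ on $C$ with logarithmic singularities, and $dd^c \Psi + \Theta$ is the current of an effective divisor.
Thus $\int_C \Theta \ge 0$.
On the other hand, \eqref{thetabound} bounds $\Theta$ from above by $O(t^{-1/2}) N_n(t) (f^* \nu + g^* \nu)$, and integration gives the upper bound.
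\end{proof}

\begin{lemma} \label{counting}
Let $D$ be sufficiently large and let $t = D^{1/6} / \log^2 D$.
Then
\begin{equation*}
\sum_{n \ge 1} \frac{e^{-2\pi n/t}}{n} N_n(t) \ll D^\varepsilon.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $z, z' \in \HH$ and choose $b, b' \in \SL_2(\R)$ with $bi = z$ and $b'i = z'$.
Let $\| \gamma \|$ be the Euclidean norm of the matrix $b^{-1} \gamma b'$.
Then $|\Trd(\gamma \bar{\gamma}')| \le \| \gamma \| \| \gamma' \|$.
In particular $\| \gamma \|^2 \ge 2 |\Nrd \gamma| \ge 2$ for every nonzero $\gamma \in O_B$.

Let $S$ be the set of $\gamma \in O_B$ of norm $n$ with $s(z, \gamma z') \le 2t$.
Its elements satisfy
\begin{equation*}
\| \gamma \|^2 = n (2 + 4 s(z, \gamma z')) \le 10nt.
\end{equation*}
A packing argument in $\R^4$ gives $\# S \ll (nt)^2$.
So the terms with $n > t \log^2 D$ contribute $O(1)$ to the sum.

Suppose that $n \le t \log^2 D$, so that $6 (10nt)^3 < D$.
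For $p \mid D$ the pairing $\Trd(\gamma \bar{\gamma}')$ on $O_B / p$ has rank at most $2$, because its radical contains the image of the maximal two-sided ideal above $p$.
Thus the Gram determinant of any three elements of $S$ is divisible by $D$.
Its absolute value is less than $D$, so it is zero.
Since the norm form of $B$ is anisotropic, $S$ spans a $\Q$-vector space of dimension at most $2$.

If $S$ is not empty, fix $\gamma_0 \in S$.
The span of $S \bar{\gamma}_0$ contains $1$, so it is a field of degree at most $2$.
The elements of $S \bar{\gamma}_0$ are integers of this field, of reduced norm $n^2$, whose conjugates have absolute value at most $10nt$.
They generate $O(n^\varepsilon)$ different ideals.
Each ideal arises $O(\log D)$ times, because the field has at most six roots of unity and real quadratic regulators are bounded from below.
Hence $N_n(t) \ll D^\varepsilon$ in this range, and the lemma follows.
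\end{proof}

We can now determine the curves that are contracted in $J_e$.

\begin{theorem} \label{contracted}
There is an absolute constant $D_0$ with the following property.
Let $D > D_0$ and $d \le 2^{\omega(D)} D^{1/25}$.
Let $f_1, \dots, f_d \colon C \to M^B_\C$ be maps such that $\sum_i \alpha \circ f_i$ is constant.
If $f_1$ is not constant, then $f_1 = w f_j$ for some $j$.
\end{theorem}

\begin{proof}
Suppose not.
We discard the constant maps.
Since $\alpha \circ w = -\alpha$, we may also discard pairs with $f_i = w f_j$, one pair at a time.
The map $f_1$ is never discarded.
So we may assume that all $f_i$ are nonconstant and that $f_i \ne w f_j$ for all $i, j$.
Put
\begin{equation*}
E = \max_i \deg f_i, \qquad t = D^{1/6} / \log^2 D, \qquad u_n = e^{-2\pi n/t}, \qquad v_n = e^{-2\pi nt/D}.
\end{equation*}
We estimate in two ways the number
\begin{equation*}
\Sigma = \sum_{i,j} \sum_{n \ge 1} \frac{v_n I_n(f_i, w f_j) - u_n I_n(f_i, f_j)}{n}.
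\end{equation*}

By \eqref{Kunneth} and \eqref{Lvalue},
\begin{equation*}
\Sigma = 2d \Big( \sum_i \deg f_i \Big) \sum_{n \ge 1} \frac{(v_n - u_n) \deg T_n}{n} + 2 \sum_{\phi \in \mathcal{B}} L(\phi,1) \Big\| \sum_i f_i^* \phi \Big\|^2.
\end{equation*}
Every term of the last sum is zero, because the hypothesis gives $\sum_i f_i^* \phi = 0$ whenever $L(\phi,1) \ne 0$.
Moreover
\begin{equation*}
\sum_{n \ge 1} \frac{v_n \deg T_n}{n} \le \sum_{l, m \ge 1} \frac{v_{lm}}{m} \le \frac{\zeta(2) D}{2\pi t}.
\end{equation*}
Therefore
\begin{equation} \label{upper}
\Sigma \le d^2 E D / t.
\end{equation}

On the other hand, apply the lower bound of \cref{intersection} to $I_n(f_i, w f_j)$ and the upper bound to $I_n(f_i,f_j)$.
Together with \cref{counting} this gives
\begin{equation*}
\Sigma \ge 2V \sum_{i,j} \deg f_i \sum_{n \ge 1} \frac{u_n r_n(f_i,f_j) - v_n r_n(f_i, w f_j)}{n} - O(d^2 E V D^\varepsilon t^{-1/2}).
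\end{equation*}
For any $f, g$ we have $\sum_n r_n(f,g)/n = \zeta(2) \kappa(f,g)$ and
\begin{equation*}
\sum_{n \ge 1} \frac{(1 - u_n) r_n(f,g)}{n} \le \sum_{m \ge 1} \min \Big( \frac{1}{m^2}, \frac{2\pi}{t} \Big) \ll t^{-1/2}.
\end{equation*}
Since $v_n \le 1$, it follows that $\Sigma \ge \zeta(2) V Q - O(d^2 E V D^\varepsilon t^{-1/2})$, where
\begin{equation*}
Q = 2 \sum_{i,j} \deg f_i \, \big( \kappa(f_i,f_j) - \kappa(f_i, w f_j) \big).
\end{equation*}
Write the formal sum $\sum_i ([f_i] - [w f_i])$ as $\sum_g m_g [g]$.
Then
\begin{equation*}
Q = \sum_{g,g'} m_g m_{g'} \kappa(g,g') \deg g.
\end{equation*}
We have $m_{f_i} > 0$ for every $i$, because no $f_i$ equals any $w f_j$.
Applying \cref{positivity} to each isogeny class gives $Q \ge E/\zeta(2)$.
Hence
\begin{equation} \label{lower}
\Sigma \ge E V \big( 1 - O(d^2 D^\varepsilon t^{-1/2}) \big).
\end{equation}

Comparing \eqref{upper} and \eqref{lower}, we get $d^2 \gg D^{1/12 - \varepsilon}$.
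But $d^2 \ll D^{2/25 + \varepsilon}$, and $2/25 < 1/12$.
So $D$ is bounded by an absolute constant.
\end{proof}

\section{The Brauer--Manin sets of Shimura curves} \label{Section:BM}

We first recall some descent theory from \cite{Stoll}.
For an abelian variety $A$ over a number field $k$, let $\Selhat(k,A)$ be the inverse limit of the $N$-Selmer groups.
It is an extension of the Tate module of the Tate--Shafarevich group by the profinite completion of $A(k)$.
In particular its torsion subgroup is that of $A(k)$.
It maps to $A(k_v)$ for every finite place $v$.
We use the following two facts.

\begin{enumerate}
\item[(a)] Let $\beta \colon X \to A$ be a morphism from a smooth projective curve, and let $x \in X(\A_k)^{\Br}$.
Then the points $\beta(x_v)$ are the localizations of one element of $\Selhat(k,A)$ \cite[Corollaries 6.2 and 7.3]{Stoll}.
\item[(b)] There is a positive integer that kills $H^1(\Gal(k(A[N])/k), A[N])$ for all $N$.
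This is a consequence of Serre's theorem on homotheties; see \cite[Section 3]{Stoll}.
\end{enumerate}

The next lemma is a variant of \cite[Theorem 3.11]{Stoll}.

\begin{lemma} \label{covering}
Let $X$ be a smooth projective curve of positive genus over a number field $k$, with $X(k) \ne \varnothing$.
Let $x, y_1, \dots, y_r \in X(\A_k)^{\Br}$.
Assume that $x_v \in \{ y_{1,v}, \dots, y_{r,v} \}$ for every finite place $v$.
Then $x$ has the same image in $X(\A_{k,f})$ as one of the $y_j$.
\end{lemma}

\begin{proof}
Embed $X$ in its Jacobian $A$.
By (a) there is $c_j \in \Selhat(k,A)$ whose localization at each finite $v$ is $x_v - y_{j,v}$.
Suppose that no $c_j$ is zero.
It suffices to find a finite place at which no $c_j$ vanishes.
A nonzero torsion point vanishes at no finite place, so we may assume that all $c_j$ have infinite order.

For every $N$, the class $c_j$ restricts to a homomorphism $G_{k(A[N])} \to A[N]$.
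By (b) we can choose $N$ so that each of these homomorphisms has order greater than $r$.
Their kernels then have index greater than $r$, so they do not cover $G_{k(A[N])}$.
By the Chebotarev density theorem some Frobenius element lies outside all of them.
No $c_j$ vanishes at the corresponding place of $k$.
\end{proof}

From now on we assume that $D > D_0$, and we enlarge $D_0$ so that $D_0^{1/25} \ge 2$.
Let $W$ be a group of Atkin--Lehner involutions with $w \notin W$, possibly trivial, and put $X = M^B / W$.
Then $w$ induces a nontrivial involution of $X$.
The map $\sum_{u \in W} \alpha \circ u$ descends to a map $\beta \colon X \to J_e$ over $\Q$.

\begin{proposition} \label{finiteset}
There is a finite set $Z \subseteq X(\Qbar)$ with the following property.
Let $n \le D^{1/25}$, let $\Omega$ be a field containing $\Qbar$, and let $x_1, \dots, x_n \in X(\Omega)$ satisfy $\sum_i \beta(x_i) \in J_e(\Q)$.
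Then $x_1 \in Z$, or $x_1 = w x_j$ for some $j$.
\end{proposition}

\begin{proof}
By \cref{KLtheorem} the condition $\sum_i \beta(x_i) \in J_e(\Q)$ defines a closed subset of $X^n_{\Qbar}$.
Let $\Phi$ be one of its irreducible components.
It suffices to show that on $\Phi$ either $x_1$ is constant or $x_1 = w x_j$ for some $j$.

If neither holds, then neither holds on some irreducible curve in $\Phi_\C$.
A smooth projective covering $C$ of this curve lifts to a map $(g_1, \dots, g_n) \colon C \to (M^B_\C)^n$.
Apply \cref{contracted} to the $n \cdot \# W$ maps $u g_i$, where $u \in W$.
It gives $g_1 = w u g_j$ for some $u$ and $j$.
Thus $x_1 = w x_j$ on the curve, a contradiction.
\end{proof}

The case $n = 1$ shows that $\beta$ is not constant, so $X$ has positive genus.
We enlarge $Z$ so that it is not empty and contains the fixed points of $w$.
It depends only on $X$.

\begin{theorem} \label{main}
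Let $k$ be a number field of degree at most $D^{1/25}$ and let $x \in X(\A_k)^{\Br}$.
Then one of the following holds.
\begin{enumerate}
\item The point $x$ is a $k$-rational point, and it belongs to $Z$.
\item There is a quadratic step $k_0 \subseteq k_1$ of $k$ such that the finite part of $x$ lies in $X(\A_{k_1,f})$ and is sent to that of $wx$ by the nontrivial element of $\Gal(k_1/k_0)$.
\end{enumerate}
In particular, if $k$ has no quadratic step, then $X(\A_k)^{\Br} = X(k)$.
\end{theorem}

\begin{proof}
Let $k'$ be a finite Galois extension of $\Q$ that contains $k$ and the fields of definition of the points of $Z$.
Each embedding $\tau \colon k \to k'$ gives a point $\tau x \in X(\A_{k'})$.
By corestriction of Brauer classes, $\tau x$ lies in $X(\A_{k'})^{\Br}$.

By (a), the point $\beta(x)$ comes from an element of $\Selhat(k,J_e)$.
Its corestriction $b$ lies in $\Selhat(\Q,J_e)$, which equals $J_e(\Q)$ by \cref{KLtheorem}.
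Corestriction is compatible with the local trace maps.
Hence
\begin{equation*}
\sum_\tau \beta((\tau x)_v) = b
\end{equation*}
for every finite place $v$ of $k'$.
By \cref{finiteset}, at each such place $x_v$ equals a point of $Z$ or one of the points $(w \tau x)_v$.
We now identify adelic points with their finite parts.
By \cref{covering} over $k'$, either $x \in Z$ or $x = w \tau x$ for some $\tau$.
If $x = wx$, then $x_v \in Z$ for all finite $v$, and \cref{covering} again gives $x \in Z$.

Suppose that $x \in Z$.
Since $x$ is fixed by $\Gal(k'/k)$, it is a $k$-rational point at all finite places.
A point of the Brauer--Manin set that lies in a finite subscheme at all finite places is rational, including its archimedean components \cite[Theorem 8.2]{Stoll}.
So the first case holds.

Otherwise $wx$ is a conjugate of $x$ under $\Gal(k'/\Q)$, and it is different from $x$.
Let $H_1$ be the stabilizer of $x$ and let $H_0$ be the stabilizer of $\{ x, wx \}$.
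Since $w$ is an involution defined over $\Q$, we have $[H_0 : H_1] = 2$.
Also $H_1$ contains $\Gal(k'/k)$.
So the second case holds for the fixed fields $k_0$ and $k_1$ of $H_0$ and $H_1$.
\end{proof}

\begin{proof}[Proof of \cref{intro2}]
We take $X = M^B$.
Since $M^B(\Q) = \varnothing$, a point of $Z$ that is rational over a primitive field generates that field.
So the first case of \cref{main} occurs for only finitely many primitive fields, the quadratic ones included.
This proves the first statement.

Suppose that the second case occurs for a quadratic field $k$.
Let $q \nmid D$ be a prime that ramifies in $k$, and let $v$ be the place above it.
The Galois involution acts trivially on the residue field of $v$, so the reduction of $x_v$ is a point of $M^B(\F_q)$ fixed by $w$.

Let $Y$ be the fixed scheme of $w$ on the smooth model of $M^B$.
It is finite and \'etale outside finitely many primes.
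Complex conjugation fixes no point of $Y(\Qbar)$, because $M^B(\R) = \varnothing$.
By the Chebotarev density theorem, $Y(\F_q) = \varnothing$ for a set of primes $q \nmid D$ of positive density.
The field $k$ is unramified at all of these primes.
The sum of their reciprocals diverges, so such quadratic fields have density zero.
\end{proof}

\begin{remark} \label{local}
The obstruction in \cref{intro2} is in general not a local one.
The curve $M^B$ has points over almost all completions of $\Q$, and over a quadratic extension of each of the others \cite{Clark}.
By weak approximation, in every even degree there are infinitely many primitive fields $k$ with $M^B(\A_k) \ne \varnothing$.
\end{remark}

\section{Quadratic fields} \label{Section:quadratic}

In this section $K$ is a quadratic field, and neither $\Q(\sqrt{-1})$ nor $\Q(\sqrt{-3})$ splits $B$.
We fix $x \in M^B(\A_K)^{\fin}$ and construct a point of $M^B(K)$.
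Since $M^B(\R) = \varnothing$, the field $K$ is imaginary.

We first attach Galois representations to $x$.
By the assumption on $B$, a QM-abelian surface in characteristic zero has no automorphisms other than $\pm 1$.
So full level structures give torsors over $M^B$ under the constant groups $(O_B/N)^* / \pm 1$, defined over $\Q$.
Here we identify $B$ with its opposite by the standard involution.
A point $y \in M^B(F)$ over a field $F$ thus gives a homomorphism $r_y \colon G_F \to \hat{O}_B^* / \pm 1$, up to conjugacy.
Over any field on which $y$ is represented by a surface, $r_y$ is the action on the Tate module.

Let $v \nmid D$ be a finite place of $K$.
Then $x_v$ is represented by a surface over $K_v$ with potentially good reduction \cite[Sections 1 and 3]{Jordan}.
The inertia group acts on its Tate modules prime to $v$ through automorphisms of the reduction that have finite order and commute with $O_B$.
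Such an automorphism other than $\pm 1$ would embed $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$ into $B_\ell$ for all $\ell \mid D$, which is excluded.
Hence $r_{x_v}$ modulo $N$ is unramified when $v \nmid DN$.

For each $N$ there is a homomorphism $G_K \to (O_B/N)^* / \pm 1$ that is conjugate to $r_{x_v}$ on every decomposition group, because $x$ survives the torsor of level $N$.
These homomorphisms are unramified outside $DN$, so there are finitely many of them.
By compactness there is a homomorphism $r \colon G_K \to \hat{O}_B^* / \pm 1$ that is conjugate to $r_{x_v}$ on every decomposition group.
For each prime $\ell$ it gives
\begin{equation*}
r_\ell \colon G_K \to O_{B,\ell}^* / \pm 1, \qquad \bar{r}_\ell \colon G_K \to B_\ell^* / \Q_\ell^*.
\end{equation*}
These inherit the following properties from the local points.

\begin{enumerate}
\item[(c)] For $v \nmid D\ell$ the map $r_\ell$ is unramified at $v$.
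The reduced characteristic polynomial of $r_\ell(\Frob_v)$ is $T^2 \pm a_v T + N(v)$, where $a_v$ is an integer independent of $\ell$ and $a_v^2 \le 4N(v)$.
\item[(d)] For $v \mid \ell$, the restriction of $r_\ell$ to an open subgroup of the decomposition group lifts to a two-dimensional de Rham representation over $\Qbar_\ell$ with Hodge--Tate weights $0$ and $1$.
\end{enumerate}

Let $p$ be the largest prime dividing $D$.
It tends to infinity with $D$.
We distinguish two cases according to the image of $\bar{r}_p$.

\begin{proposition} \label{CMcase}
Assume that $p$ is larger than an absolute constant and that the image of $\bar{r}_p$ is not open.
Then $M^B(K)$ contains a CM point.
\end{proposition}

\begin{proof}
Since $B_p$ is a division algebra, the proper Lie subalgebras of its trace zero part have dimension at most one.
The image of $\bar{r}_p$ is infinite by (d).
So it normalizes a quadratic subfield $L_p$ of $B_p$.
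Let $K'$ be the extension of $K$, of degree at most $2$, that corresponds to the inverse image of $L_p^* / \pm 1$.

The character $\psi = r_p^2 \colon G_{K'} \to L_p^*$ is Hodge--Tate, with weights in $\{0,2\}$.
By \cite[Chapter III]{Serre} it comes from an algebraic Hecke character, which we also call $\psi$.
We take its values in a finite Galois extension $F$ of $\Q$ containing $K'$.
By (c), for almost all primes $v$ of $K'$ we have $\psi(v) = \pi_v^2$, where $\pi_v$ is a root of a polynomial $T^2 - aT + N(v) \in \Z[T]$ with $a^2 \le 4N(v)$.

The infinity type of $\psi$ is a homomorphism of tori $\Res_{K'/\Q} \G_m \to \Res_{F/\Q} \G_m$.
The prime elements congruent to $1$ modulo the conductor are Zariski dense in the source, and almost all of them have images of degree at most $2$.
Since $F$ has finitely many subfields and the source is connected, the image lies in $\Res_{L/\Q} \G_m$ for one subfield $L \subseteq F$ of degree at most $2$.
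Hence there is $m \ge 1$ with $\psi(v)^m \in L$ for almost all $v$.

Let $v$ be a prime of $K'$ of degree one above a large prime $q$.
At each prime of $F$ above $q$, the valuation of $\psi(v)$ is $0$ or $2$.
Since $|\psi(v)| = q$, the number $\psi(v)^m$ is not rational.
Thus $L = \Q(\pi_v)$, and this field is imaginary quadratic.
By (c) it embeds into $B_\ell$ for every $\ell \mid D$.
So $L$ splits $B$, and $L_p \isom L \otimes \Q_p$.

The integer $\pi_v$ of $L$ has norm $q$, so $q$ splits completely in the Hilbert class field $H$ of $L$.
This holds for all large primes $q$ with a factor of degree one in $K'$.
Bauer's theorem gives $H \subseteq K'$.
So $L$ has class number at most $2$, and there are only finitely many such fields.
As $p$ is large, it is unramified in $L$.
The elements of $B_p^*$ that induce the nontrivial automorphism of $L_p$ then have reduced norm of odd valuation, and none of them lies in $O_{B,p}^*$.
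Therefore $K' = K$ and $H \subseteq K$.

Since $L$ splits $B$, the curve $M^B$ has points with CM by $O_L$.
They are rational over $H$ by \cite{ShimuraCM}, and hence over $K$.
\end{proof}

For the other case we use the following lemma.
By the adjoint representation of a homomorphism into $B_1^* / \Q_\ell^*$, where $B_1$ is a quaternion algebra over $\Q_\ell$, we mean its action on the trace zero part $B_1^0$.

\begin{lemma} \label{rigidity}
For $i = 1, 2$ let $B_i$ be a quaternion algebra over $\Q_\ell$ and let $\rho_i \colon G \to B_i^* / \Q_\ell^*$ be a group homomorphism.
Assume that the adjoint representations have the same character and that one of them is absolutely irreducible.
Then there is a unique isomorphism $B_1 \to B_2$ of $\Q_\ell$-algebras that carries $\rho_1$ to $\rho_2$.
\end{lemma}

\begin{proof}
There is a $G$-isomorphism $B_1^0 \to B_2^0$, unique up to a scalar.
The bracket is a $G$-isomorphism $\bigwedge^2 B_i^0 \to B_i^0$.
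By Schur's lemma, exactly one nonzero multiple of our map preserves the bracket.
This multiple also preserves the Killing form, so it extends to an isomorphism of algebras.
\end{proof}

\begin{proposition} \label{modular}
Assume that $p \ge 5$, that the image of $\bar{r}_p$ is open, and that $x$ is in the second case of \cref{main}.
Then there is a newform $f$ of weight $2$ with a $p$-adic representation $\rho \colon G_\Q \to \GL_2(\Qbar_p)$ whose projectivization restricts to $\bar{r}_p$ on $G_K$.
\end{proposition}

\begin{proof}
Call an element of the compact group $B_p^* / \Q_p^*$ \emph{odd} if its reduced norm has odd valuation.
The involution $w$ divides a surface by its torsion under the two-sided ideal of norm $D$.
So it changes the representation at $p$ by conjugation by an odd element.
Let $c \in G_\Q$ be a complex conjugation.
By assumption $cx = wx$ at the finite places.
Hence $\bar{r}_p(cgc)$ is conjugate to $\bar{r}_p(g)$ by an odd element whenever $g \in G_K$ is a Frobenius element.
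By compactness and the Chebotarev density theorem, this holds for all $g \in G_K$.

By \cref{rigidity} there is a unique $h \in B_p^* / \Q_p^*$ with $\bar{r}_p(cgc) = h \bar{r}_p(g) h^{-1}$ for all $g \in G_K$.
Uniqueness gives $h^2 = 1$.
So $\bar{r}_p$ extends to $G_\Q$, with $c$ sent to $h$.
We claim that $h \ne 1$.
Otherwise every element of the image of $\bar{r}_p$ would commute with an odd element.
But this image is open, so it contains an element of order greater than $2$ of an unramified torus.
The centralizer of that element is the torus, which has no odd elements.

By Tate's theorem (see \cite{Patrikis}), the extension lifts to a continuous representation $\rho \colon G_\Q \to \GL_2(\Qbar_p)$ that is unramified almost everywhere.
It is irreducible, and $\det \rho(c) = -1$ because $h \ne 1$.
After twisting by a character of the cyclotomic $\Z_p$-extension, we may assume that $\det \rho$ is the cyclotomic character times a character of finite order.
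Then $\rho$ and $r_p$ agree up to sign on an open subgroup.
By (d), the representation $\rho$ is de Rham at $p$ with weights $0$ and $1$.

For $p \ge 5$, every continuous irreducible odd representation $G_\Q \to \GL_2(\Qbar_p)$ that is unramified almost everywhere and de Rham at $p$ with distinct weights is a twist of the representation of a cuspidal eigenform.
This is \cite[Theorem 1.0.4]{Pan}, which builds on work of Kisin, Emerton and others.
For our weights it says that $\rho$ comes from a newform of weight $2$.
\end{proof}

The last step uses the action of the Galois group on isogeny trees, as in the work of Elkies \cite{Elkies} on $\Q$-curves.

\begin{theorem} \label{quadratic}
There is an absolute constant $D_1$ with the following property.
Assume that $D > D_1$ and that neither $\Q(\sqrt{-1})$ nor $\Q(\sqrt{-3})$ splits $B$.
If $K$ is a quadratic field with $M^B(\A_K)^{\fin} \ne \varnothing$, then $M^B(K) \ne \varnothing$.
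\end{theorem}

\begin{proof}
Keep the notation above.
By \cref{main,CMcase} we may assume that the hypotheses of \cref{modular} hold.
Let $A_f$ be the abelian variety over $\Q$ attached to $f$, and let $g$ be its dimension.

We first find a QM-abelian surface over $\Qbar$.
On a small open subgroup of $G_\Q$, the representation $\rho$ is absolutely irreducible, and its Frobenius traces are integers by (c).
So the representations of all the conjugates of $f$ become isomorphic on such a subgroup.
By Faltings' theorem \cite{Faltings}, $\End^0(A_{f,\Qbar})$ is a central simple $\Q$-algebra of degree $g$.
Thus $A_{f,\Qbar}$ is isogenous to a power of a simple abelian variety of some dimension $e$, whose endomorphism algebra is a division algebra of dimension $e^2$.
That algebra acts on a homology group of dimension $2e$, so $e \le 2$.
Let $A$ be the simple factor if $e = 2$, and its square if $e = 1$.
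Then $A$ is a surface and $B' = \End^0 A$ is a quaternion algebra over $\Q$.

Choose a finite Galois extension $F$ of $\Q$ containing $K$, over which $A$, its endomorphisms and the decomposition of $A_f$ are defined.
For each $\ell$, the group $G_F$ acts on $V_\ell A$ through the units of $\End_{B'} V_\ell A \isom B'_\ell$.
The adjoint representation is absolutely irreducible, by Faltings' theorem over the finite extensions of $F$.
Its Frobenius traces are rational and independent of $\ell$.
For $\ell = p$ they agree with those of the adjoint representation of $\bar{r}_p$, so by (c) they agree with those of $\bar{r}_\ell$ for every $\ell$.
By \cref{rigidity} we get isomorphisms $B'_\ell \isom B_\ell$ that identify the projective action of $G_F$ on $V_\ell A$ with $\bar{r}_\ell|_{G_F}$.
In particular $B' \isom B$.
After an isogeny, we may assume that $O_B$ acts on $A$.

It remains to find a $K$-rational point in the isogeny class of $A$.
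Let $\mathcal{T}_\ell$ be the set of $O_B$-stable lattices in $V_\ell A$ modulo $\Q_\ell^*$.
Let $\mathcal{T}$ be the product of these sets, restricted with respect to the Tate modules.
Each point of $\mathcal{T}$ determines a QM-abelian surface isogenous to $A$, so we have a map $\mathcal{T} \to M^B(\Qbar)$.

Since $A_f$ is defined over $\Q$, every conjugate ${}^\sigma\! A$ is isogenous to $A$.
By the Skolem--Noether theorem there is a $B$-linear quasi-isogeny ${}^\sigma\! A \to A$, and it is unique up to $\Q^*$.
Composing it with $\sigma \colon V_\ell A \to V_\ell ({}^\sigma\! A)$ defines homomorphisms
\begin{equation*}
\rho'_\ell \colon G_\Q \to (\End_B V_\ell A)^* / \Q_\ell^* \isom B_\ell^* / \Q_\ell^*.
\end{equation*}
They give an action of $G_\Q$ on $\mathcal{T}$ for which the map $\mathcal{T} \to M^B(\Qbar)$ is equivariant.

The maps $\rho'_\ell$ and $\bar{r}_\ell$ agree on the normal subgroup $G_F$.
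The image of $G_F$ has trivial centralizer by \cref{rigidity}, so they agree on all of $G_K$.
Now $\bar{r}_\ell$ takes values in the image of the compact group $O_{B,\ell}^*$, which stabilizes a lattice.
Hence $G_K$ fixes a point of $\mathcal{T}_\ell$ for every $\ell$.
The base point of $\mathcal{T}$ has a finite orbit, so for almost all $\ell$ we may take this fixed point to be the class of $T_\ell A$.
Thus $G_K$ fixes a point of $\mathcal{T}$, and its image lies in $M^B(K)$.
\end{proof}

\begin{remark}
Let $B$ be as in \cref{quadratic}.
Together with \cref{main}, it shows that finite descent is the only obstruction to the Hasse principle for $M^B$ over every primitive number field of degree at most $D^{1/25}$.
\end{remark}

\end{document}
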